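\documentclass[11pt]{article}
\usepackage{fullpage,amsmath,amssymb,amsthm}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{clm}[thm]{Claim}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{dfn}[thm]{Definition}
\newtheorem{obs}[thm]{Observation}

\newcommand{\En}{\mathcal{E}}
\newcommand{\lo}{\mathsf{lo}}
\newcommand{\hi}{\mathsf{hi}}
\newcommand{\Out}{\mathsf{Out}}
\newcommand{\In}{\mathsf{In}}
\newcommand{\clip}{\mathsf{clip}}
\newcommand{\size}{\mathsf{size}}
\newcommand{\bp}{\mathbf{p}}

\title{Computing Planar Separators in Logarithmic Space}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We study the work space needed to find small separators in planar graphs. We give a deterministic $O(\log n)$-space algorithm that finds a balanced separator of size $O(\sqrt n)$ in any $n$-vertex planar graph. More generally, given vertex weights and any $k$, it finds $O(\sqrt{kn})$ vertices whose removal leaves no component with more than a $1/k$ fraction of the weight. In the same space we compute a tree decomposition of width $O(\sqrt n)$. These sizes are optimal up to constant factors. The best previous space bound that we know of is $O(\log^2 n)$, already for a single separator.

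The algorithm reads its cuts off electrical potentials. It estimates them using the recent derandomization of logarithmic space, in its form for promise problems. Without that result, the same algorithm runs in space $O(\log n\log\log n)$.
\end{abstract}

\section{Introduction}

A \emph{balanced separator} of a vertex-weighted graph is a set $S$ of vertices such that the remaining vertices can be split into two parts with no edge between them, each having at most two thirds of the total weight. Lipton and Tarjan~\cite{LT79} proved that every planar graph on $n$ vertices has a balanced separator of size $O(\sqrt n)$. Their theorem is the basis of divide and conquer on planar graphs. Applied recursively, it yields approximation schemes~\cite{LT80}, nested dissection~\cite{LRT79}, and the divisions used in shortest-path algorithms~\cite{Fre87}.

Such separators can be found in linear time~\cite{LT79} and in parallel~\cite{Mil86,GM87}. Less is known about space. Planar embedding~\cite{AM04,Rei08} and planar isomorphism~\cite{DLNTW09} are in logarithmic space, and so is finding a tree decomposition of a graph of bounded treewidth~\cite{EJT10}. The Lipton--Tarjan algorithm, however, starts with a breadth-first search. Distances in planar graphs can be computed in $\mathsf{UL}\cap\mathsf{coUL}$~\cite{TW10}, which gives deterministic space $O(\log^2 n)$. To the best of our knowledge, no smaller bound has been published for finding a separator of size $O(\sqrt n)$. This leads to the following question.

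\begin{center}
\emph{Can planar separators of optimal size be found in logarithmic space?}
\end{center}

We show that they can, even if the graph is to be broken into many pieces. Weights are nonnegative integers given in binary.

\begin{thm}\label{thm:main}
There is a deterministic logarithmic-space algorithm that, given a planar graph $G$ on $n$ vertices, vertex weights of total $W$, and an integer $k\ge 1$, outputs a set $S$ of $O(\sqrt{kn})$ vertices such that every component of $G-S$ has weight at most $W/k$.
\end{thm}

\begin{cor}\label{cor:sep}
A balanced separator of size $O(\sqrt n)$ in a planar graph can be computed in deterministic logarithmic space.
\end{cor}

The square grid shows that the size bounds cannot be improved in general. Theorem~\ref{thm:main} does not follow from Corollary~\ref{cor:sep} by the usual recursion, which would take space $O(\log n\log k)$. As a sample application, take unit weights and $k=\lceil n/\log n\rceil$, and solve each component by exhaustive search, as in~\cite{LT80}. This gives a $(1-O(1/\sqrt{\log n}))$-approximation of the maximum independent set of a planar graph in logarithmic space.

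Our method also gives a complete nested dissection. An \emph{elimination forest} of $G$ is a rooted forest on $V(G)$ in which every edge of $G$ joins a vertex to one of its ancestors. The sets of ancestors are the bags of a tree decomposition.

\begin{thm}\label{thm:forest}
An elimination forest of depth $O(\sqrt n)$ of a planar graph, and hence a tree decomposition of width $O(\sqrt n)$, can be computed in deterministic logarithmic space.
\end{thm}

Both algorithms are logarithmic-space reductions to estimating random-walk probabilities. For that task we invoke the recent preprint proving $\mathsf{L}=\mathsf{BPL}$~\cite{Ope26}. We need the promise form of this equality, stated as Theorem~\ref{thm:bpl}, and we use it only in Claim~\ref{clm:compute}. If it is replaced by the Laplacian solver of~\cite{MRSV17}, all our results hold with space $O(\log n\log\log n)$, for weights of polynomial length. We do not know whether the theorems extend to all minor-free graphs.

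\subsection{An overview of the algorithm}

\paragraph{A substitute for coordinates.}
Separators are easy to find in a circle packing of the graph: one cuts along a suitable circle~\cite{MTTV97}. We do not know how to compute a packing in small space, and its disks may be exponentially small. We therefore use the packing only in the analysis. The algorithm passes to a triangulation of bounded degree, grounds one vertex, and works with the Green function $g(x,y)$. This is the potential at $y$ when a unit current enters at $x$. It plays the role of $\log(1/\text{distance})$, so exponentially small distances become numbers of polynomial size, and a small additive error does no harm.

\paragraph{Three properties.}
We show that $g$ satisfies the ultrametric inequality up to an additive constant, and that only boundedly many vertices can be nearly equidistant. Furthermore, truncating $g(x,\cdot)$ to an interval of length one gives a function of constant energy. A random level set of such a function cuts $O(\sqrt m)$ out of any $m$ given edges, in expectation. Apart from the degree bound, nothing else about the graph is used.

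\paragraph{Avoiding recursion.}
To prove Theorem~\ref{thm:main} we make all cuts at once. Every vertex proposes two functions of constant energy and light support. One is supported on a ball. The other is supported on a ball from which a small heavy ball may have been removed, which is needed where the graph looks like a long tube. We show that among any sufficiently large multiple of $k$ vertices there are two that cover each other with their proposals. A randomized rounding then cuts $O(\sqrt{kn})$ edges. It uses $O(\log n)$ random bits, so we can try all outcomes.

For Theorem~\ref{thm:forest} we do recurse, but each piece is enclosed in a set that has an $O(\log n)$-bit description. The next cut depends only on this set, so earlier cuts can be forgotten.

\subsection{Relation to previous work}

\paragraph{Separators in small space.}
Imai et al.~\cite{INPVW13} compute a planar separator in polynomial time and $\widetilde O(\sqrt n)$ space, as a step in their algorithm for directed planar reachability. Corollary~\ref{cor:sep} reduces the space of this step to $O(\log n)$, still in polynomial time. Spielman and Teng~\cite{ST07} use circle packing to analyze cuts obtained from the second eigenvector. A single such cut is sparse but need not be balanced, and they obtain balance by repetition.

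\paragraph{Techniques that we borrow.}
Claim~\ref{clm:drop} is a discrete form of the classical length--area (Courant--Lebesgue) argument. The logarithmic test function in Claim~\ref{clm:equi} is standard in the study of random walks on circle packings~\cite{BS01,GN13}. Claim~\ref{clm:pack} is related to a counting lemma of Benjamini and Schramm~\cite{BS01} and to the size bound for net-trees~\cite{HM06}. The rounding scheme is that of C\u{a}linescu, Karloff and Rabani~\cite{CKR05}, with an approximately min-wise independent order~\cite{Ind01}. The shells of Section~\ref{sec:forest} are analogous to the cells of a balanced box-decomposition tree~\cite{AMNSW98}.

\section{Preliminaries}

The input is read-only, the output is write-only, and only work space is counted. We freely compose a constant number of logarithmic-space algorithms. Connected components~\cite{Rei08}, planar embeddings~\cite{AM04,Rei08}, and sums and products of two binary integers are computable in logarithmic space, as are iterated sums. We use two further results.

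\begin{thm}[\cite{Ope26}, promise form of $\mathsf L=\mathsf{BPL}$]\label{thm:bpl}
Given a substochastic rational matrix $P$, indices $u,v$, and integers $j,q$ in unary, a number within $1/q$ of $P^j(u,v)$ can be computed in deterministic logarithmic space.
\end{thm}

\begin{thm}[Circle packing~\cite{Koe36} and the ring lemma~\cite{RS87}]\label{thm:koebe}
Every simple plane triangulation, with any prescribed outer face, is the contact graph of disks in the plane with disjoint interiors. Joining the centers of tangent disks gives a straight-line drawing with that outer face. If $u$ has degree $d$ and is not on the outer face, then the radii satisfy $r_v\ge c_d r_u$ for every neighbor $v$ of $u$, where $c_d>0$ depends only on $d$.
\end{thm}

We first reduce to triangulations of bounded degree.

\begin{clm}\label{clm:triang}
Given a planar graph $G$ with $n\ge2$ vertices, one can compute in logarithmic space a simple plane triangulation $T$ with maximum degree at most $9$ and $N$ vertices, $34\le N=O(n)$, together with disjoint connected sets $K_v\subseteq V(T)$ for $v\in V(G)$, such that $K_u$ and $K_v$ are adjacent whenever $uv\in E(G)$.
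\end{clm}
\begin{proof}
Make $G$ connected by adding a path through one vertex of each component, and embed it. Let $m$ be the number of edges. Replace each vertex of degree $d$ by a cycle of length $2d$, allotting two consecutive vertices to each incident edge in cyclic order. Replace each edge by two edges that join the corresponding pairs and bound a quadrilateral. Then subdivide every edge, and let $K_v$ be the subdivided cycle of $v$. The result is a simple plane graph of maximum degree $3$, with $10m$ vertices and $12m$ edges. Each of its faces is bounded by a simple cycle.

Inside each face $u_1\dots u_l$ draw a new cycle $u'_1\dots u'_l$, join $u'_i$ to $u_i$ and $u_{i+1}$, and triangulate the inside of the new cycle by a zigzag path. Old vertices now have degree at most $9$, new vertices have degree at most $6$, and $N=34m$. All these steps only require tracing faces.
\end{proof}

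From now on $T=(V,E)$ is this triangulation and $t\in V$ is an arbitrary fixed vertex. For $f:V\to\mathbb R$ and an edge $e=uv$, write $|\nabla f(e)|=|f(u)-f(v)|$. The \emph{energy} of $f$ is $\En(f)=\sum_e|\nabla f(e)|^2$. Note that $\sqrt{\En}$ is a seminorm and that $\En(\min\{f,f'\})\le\En(f)+\En(f')$. Let $\clip(x)=\min\{1,\max\{0,x\}\}$.

\begin{dfn}[Green function]
For $s\in V$, let $g(s,\cdot)$ be the unique function $h$ with $h(t)=0$ and
\[
\sum_{u:\,uv\in E}\big(h(v)-h(u)\big)=\mathbf 1[v=s]-\mathbf 1[v=t]\qquad\text{for all }v\in V.
\]
\end{dfn}

On $V\setminus\{t\}$, the matrix $g$ is the inverse of the Laplacian with the row and column of $t$ deleted, so $g$ is symmetric. Also $0\le g(s,v)\le g(s,s)\le N-1$, since $g(s,s)$ is the effective resistance between $s$ and $t$.

\begin{obs}\label{obs:green}
Let $h=g(s,\cdot)$, let $\emptyset\ne X\subsetneq V$, and let $\partial X$ be the set of vertices outside $X$ that have a neighbor in $X$.
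\begin{enumerate}
\item If $t\notin X$, then $\min_X h\ge\min_{\partial X}h$. If $s\notin X$, then $\max_X h\le\max_{\partial X}h$.
\item If $s\in X$ and $t\notin X$, then the sum of $|\nabla h|$ over the edges leaving $X$ is at least $1$.
\item If $\tilde h$ is obtained by truncating $h$ to an interval of length $l$, then $\En(\tilde h)\le l$.
\end{enumerate}
\end{obs}
\begin{proof}
The first item is the maximum principle. For the others, summation by parts gives
\[
\sum_{uv\in E}(f(u)-f(v))(h(u)-h(v))=f(s)-f(t)
\]
for every $f$. For the second item take $f=\mathbf 1_X$. For the third take $f=\tilde h$, and note that each summand is then at least $|\nabla\tilde h(uv)|^2$.
\end{proof}

\begin{clm}\label{clm:compute}
The value $g(s,v)$ can be computed to within $1/(2N)$ in deterministic logarithmic space.
\end{clm}
\begin{proof}
Assume $s,v\ne t$. Let $P$ be the transition matrix of the simple random walk on $T$, with the row and column of $t$ deleted. Then $g(s,v)=\deg(v)^{-1}\sum_{j\ge0}P^j(s,v)$. The expected time to reach $t$ from any vertex is at most $2|E|N\le6N^2$. Hence the walk survives $12N^3$ steps with probability at most $2^{-N}$, and the terms with $j\ge12N^3$ sum to at most $6N^22^{-N}\le1/(4N)$. Estimate each remaining term to within $1/(48N^4)$ using Theorem~\ref{thm:bpl}.
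\end{proof}

Alternatively, $g(s,v)=(\mathbf 1_s-\mathbf 1_t)^{\top}L^+(\mathbf 1_v-\mathbf 1_t)$, where $L^+$ is the pseudoinverse of the Laplacian. The algorithm of~\cite{MRSV17} approximates $L^+$ to inverse-polynomial accuracy in deterministic space $O(\log N\log\log N)$.

\section{The algorithm}

\subsection{The procedure \textsf{Separate}}

\begin{dfn}[Closeness, balls and ramps]
For distinct $x,y\in V$, let $\gamma(x,y)=\gamma(y,x)$ be the estimate of Claim~\ref{clm:compute}, computed with the smaller vertex first and rounded to the nearest multiple of $1/N$ in $[0,N]$. Thus $|\gamma(x,y)-g(x,y)|\le1/N$. Let $\gamma(x,x)=\infty$. For an integer $i$, define
\[
B(x,i)=\{v:\gamma(x,v)\ge i\}\qquad\text{and}\qquad \rho_{x,i}(v)=\clip(\gamma(x,v)-i).
\]
\end{dfn}

Balls shrink as $i$ grows, from $B(x,0)=V$ to $B(x,N+1)=\{x\}$. The \emph{ramp} $\rho_{x,i}$ equals $1$ on $B(x,i+1)$ and vanishes outside $B(x,i)$.

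Let $w$ be a weight function on $V$ of total $W$, and let $\eta=W/(4k)$. The procedure first sets aside the vertices of weight more than $\eta$ and resets their weights to zero. It stops if the remaining weight is at most $2\eta$. In the next definition and in the analysis, $w$ denotes the modified weights. So every vertex has weight at most $\eta$, and $2\eta<w(V)\le4k\eta$.

\begin{dfn}[Proposals]\label{dfn:prop}
For $y\in V$ define the following.
\begin{itemize}
\item $\ell(y)$ is the largest integer $i$ with $w(B(y,i))>2\eta$, and $\Out(y)=B(y,\ell(y)-10)$.
\item $\lo(y)$ is the smallest integer $i\ge-10$ with $w(B(y,i)\setminus\Out(y))\le\eta$.
\item $\hi(y)$ is the largest integer $j$ such that $w(\Out(y)\setminus B(z,j))\le\eta$ for some $z\in V$. Let $z(y)$ be the first such $z$, and let $\In(y)=B(z(y),\hi(y))$.
\end{itemize}
The two \emph{proposals} of $y$ are
\[
f_y=\rho_{y,\ell(y)+1}\qquad\text{and}\qquad
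f'_y=\begin{cases}
\rho_{y,\lo(y)}&\text{if }w(\Out(y))\le3\eta,\\
\min\{\rho_{y,\lo(y)},\,1-\rho_{z(y),\hi(y)-1}\}&\text{otherwise.}
\end{cases}
\]
We say that $y$ \emph{covers} $v$ if $f_y(v)=1$ or $f'_y(v)=1$.
\end{dfn}

These numbers are well defined, with $0\le\ell(y)\le N$ and $\lo(y)\le\ell(y)-10\le\hi(y)\le N$. The last inequality holds because removing one vertex from $\Out(y)$ leaves weight more than $\eta$. Every vertex covers itself. The support of $f_y$ has weight at most $2\eta$. The support of $f'_y$ has weight at most $\eta+3\eta$ in the first case and at most $\eta+\eta$ in the second.

\begin{obs}\label{obs:support}
The support of every proposal has weight at most $4\eta=W/k$.
\end{obs}

Let $\Phi$ be the list of all $2N$ proposals, indexed by $0,\dots,2N-1$. Let $p$ be the first prime that is at least $2N$.

\begin{center}
\fbox{\begin{minipage}{0.94\textwidth}
\textbf{Separate}$(T,w,k)$
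\begin{enumerate}
\item Let $S_0$ be the set of vertices of weight more than $\eta$, and reset their weights to zero. If the remaining weight is at most $2\eta$, then \textbf{return} $S_0$.
\item For every polynomial $\pi$ of degree at most $4$ over $\mathbb F_p$ and every $\theta\in\{0,\frac1N,\dots,\frac{N-1}N\}$:
\begin{enumerate}
\item Order $\Phi$ by the value of $\pi$ at the index, breaking ties by index.
\item Label each vertex $v$ by the first member of $\Phi_\theta(v)=\{f\in\Phi: f(v)>\theta\}$.
\item Let $F(\pi,\theta)$ be the set of edges whose endpoints have different labels.
\end{enumerate}
\item \textbf{Return} $S_0$ together with all endpoints of edges in a smallest set $F(\pi,\theta)$.
\end{enumerate}
\end{minipage}}
\end{center}

\subsection{Outline of the analysis}

Observation~\ref{obs:support} already implies that the output leaves only light components. The work lies in bounding its size. In Section~\ref{sec:geom} we prove the following lemma, which contains all the geometry that we need.

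\begin{lem}\label{lem:geom}
The function $\gamma$ has the following properties.
\begin{enumerate}
\item[(a)] $\gamma(x,z)\ge\min\{\gamma(x,y),\gamma(y,z)\}-3$ for all $x,y,z\in V$.
\item[(b)] For every $c>0$ there is a number $M(c)$, depending only on $c$, such that the following holds. If the values of $\gamma$ on pairs of distinct vertices of a set $Y$ all lie in an interval of length $c$, then $|Y|\le M(c)$.
\item[(c)] Every ramp has energy at most $25$.
\end{enumerate}
\end{lem}

In Section~\ref{sec:pack} we deduce from (a) and (b) that vertices are covered many times, in the sense of the harmonic mean. In Section~\ref{sec:round} we combine this with (c) to bound the average size of $F(\pi,\theta)$.

\subsection{The geometry of the Green function}\label{sec:geom}

Our first claim says that a large resistance between two connected sets forces a large potential drop between \emph{every} vertex of one and \emph{every} vertex of the other. This is where it matters that $T$ is a triangulation.

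\begin{clm}\label{clm:drop}
Let $A,A'$ be disjoint connected sets of vertices with $s,a\in A$ and $t,b\in A'$. Let $f:V\to[0,1]$ equal $1$ on $A$ and $0$ on $A'$. If $\En(f)<1/2$, then
\[
g(s,a)-g(s,b)\ge\frac1{\En(f)}-2 .
\]
\end{clm}
\begin{proof}
Let $h=g(s,\cdot)$ and $D=\max\{0,h(a)-h(b)\}$. Let $\tilde h$ be the truncation of $h$ to the interval $J=[h(a)-D-1,\,h(a)+1]$. By Observation~\ref{obs:green}, $\En(\tilde h)\le D+2$.

Fix $\theta\in(0,1)$. Let $U_0$ be the component of $\{f>\theta\}$ that contains $A$. Let $U'$ be the component of $V\setminus U_0$ that contains $A'$, and let $U=V\setminus U'$. Every component of $V\setminus U_0$ is adjacent to $U_0$, so $U$ is connected. Let $F_\theta$ be the set of edges between $U$ and $U'$. Each of them leaves $U_0$, and therefore joins a vertex with $f>\theta$ to a vertex with $f\le\theta$. Since $U$ and $U'$ are both connected, $F_\theta$ is a cycle in the dual of $T$. Consecutive edges of this cycle lie on a common triangle, so they share a vertex. Hence $F_\theta$ forms a connected subgraph of $T$.

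We next show that
\begin{equation}\label{eq:cut}
\sum_{e\in F_\theta}|\nabla\tilde h(e)|\ge1 .
\end{equation}
If $h$ takes values in $J$ on all endpoints of $F_\theta$, this is the second item of Observation~\ref{obs:green}. Otherwise some endpoint $v$ has $h(v)\notin J$. By the first item, applied to $U$ and to $U'$, one endpoint has $h\le h(a)$ and one has $h\ge h(b)\ge h(a)-D$. The value of $\tilde h$ at one of these two differs from $\tilde h(v)$ by at least $1$. As $F_\theta$ is connected, \eqref{eq:cut} follows.

An edge $e$ belongs to $F_\theta$ for a set of $\theta$ of measure at most $|\nabla f(e)|$. Integrating \eqref{eq:cut} and applying Cauchy--Schwarz, we get
\[
1\le\sum_e|\nabla f(e)|\,|\nabla\tilde h(e)|\le\sqrt{\En(f)(D+2)} .
\]
Thus $D\ge1/\En(f)-2>0$, and in particular $D=h(a)-h(b)$.
\end{proof}

\begin{clm}\label{clm:ultra}
For all $x,y,z\in V$ we have $g(x,z)\ge\min\{g(x,y),g(y,z)\}-2$.
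\end{clm}
\begin{proof}
Let $\mu$ be the minimum. We may assume $\mu>2$. The set $A=\{v:g(y,v)\ge\mu\}$ contains $x$ and $z$, but not $t$. It is connected, because by the maximum principle each of its components contains $y$. The function $f=\min\{g(y,\cdot),\mu\}/\mu$ has energy at most $1/\mu$. Apply Claim~\ref{clm:drop} with $A'=\{t\}$, $s=x$, $a=z$ and $b=t$.
\end{proof}

\begin{clm}\label{clm:equi}
For every $c>0$ there is a number $M$, depending only on $c$, such that every set $Y$ of more than $M$ vertices contains distinct $s,a,b$ with $g(s,a)-g(s,b)\ge c$.
\end{clm}
\begin{proof}
\emph{The drawing.}
Choose a face of $T$ that contains $t$, and call its vertices the \emph{corners}. Draw a new triangle inside this face and triangulate the band between the two, as in Claim~\ref{clm:triang}. Apply Theorem~\ref{thm:koebe} with the new triangle as the outer face, and discard the three new disks. Let $\bp_v$ and $r_v$ be the center and radius of the disk of $v$. The bounded faces of $T$, viewed as closed triangles, tile the triangle spanned by the corners. By the ring lemma, $r_u=O(r_v)$ for every edge $uv$ of $T$. All constants in this proof are absolute.

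For a bounded face $uvv'$, the side $\bp_v\bp_{v'}$ lies in the union of the disks of $v$ and $v'$. These meet the disk of $u$ only at interior points of the other two sides, so $\bp_v\bp_{v'}$ misses the disk of $u$. The ratios of the three radii range over a compact set. Hence the distance from $\bp_u$ to this side is at least $(1+c_0)r_u$ for a constant $c_0>0$. The segment from $\bp_u$ to any other center meets the side opposite $u$ in some bounded face at $u$. Therefore
\begin{equation}\label{eq:collar}
|\bp_s-\bp_u|\ge(1+c_0)r_u\qquad\text{for all }s\ne u .
\end{equation}
It follows that there is a constant $C\ge1$ such that for every vertex $s$ and any two points $\mathbf q,\mathbf q'$ in a common bounded face,
\begin{equation}\label{eq:face}
|\mathbf q-\bp_s|\le C\big(|\mathbf q'-\bp_s|+r_s\big).
\end{equation}
Indeed, the face has diameter $O(r_u)$ for each of its vertices $u$. This suffices if $s$ is one of them. Otherwise, the point of the face nearest to $\bp_s$ lies on a side, hence in the disk of one of its vertices $u$. By \eqref{eq:collar}, the face is then at distance at least $c_0r_u$ from $\bp_s$.

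\emph{Two connected sets.}
Let $\Lambda\ge1$ be a parameter, $K=C(2Ce^\Lambda+1)$, and $M=(2K+1)^2$. Let $s,a$ be two vertices of $Y$ whose centers are closest, and write $d(v)=|\bp_v-\bp_s|$. Open disks of radius $d(a)/2$ around the centers of $Y$ are disjoint. Comparing areas, some $b\in Y$ has $d(b)>Kd(a)$. Note that $r_s\le d(a)$. Put $R_0=2Cd(a)$ and $R_1=e^\Lambda R_0$.

Let $A$ be the set of vertices of the bounded faces that meet the segment $\bp_s\bp_a$. It is connected and contains $s$ and $a$. By \eqref{eq:face}, $d\le R_0$ on $A$.

Since $\bp_b$ is a convex combination of the corners, some corner $o$ satisfies $\langle\bp_o-\bp_b,\bp_b-\bp_s\rangle\ge0$. Every point of the segment $\bp_b\bp_o$ is then at distance at least $d(b)$ from $\bp_s$. Let $A'$ be the set of vertices of the bounded faces that meet this segment. It is connected and contains $b$. It also contains $t$, which is equal or adjacent to $o$. By \eqref{eq:face}, $d\ge d(b)/C-d(a)\ge R_1$ on $A'$.

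\emph{The test function.}
Let $f(v)=\clip\big(\Lambda^{-1}\ln(R_1/d(v))\big)$, with $f(s)=1$. It equals $1$ on $A$ and $0$ on $A'$. Consider an edge $uv$ with $f(u)>f(v)$. Then $d(u)<R_1$ and $d(v)>R_0$, so \eqref{eq:face} gives $d(u)>d(a)$. Moreover,
\[
|\nabla f(uv)|\le\frac{r_u+r_v}{\Lambda\, d(u)}=O\Big(\frac{r_u}{\Lambda\, d(u)}\Big).
\]
For $u\ne s$ we have $r_u\le d(u)$. So the disks of the vertices with $R\le d(u)\le2R$ lie within distance $4R$ of $\bp_s$, and these vertices satisfy $\sum(r_u/d(u))^2\le16$. The range $[d(a),R_1]$ is covered by $O(\Lambda)$ such intervals, and degrees are bounded. Hence $\En(f)=O(1/\Lambda)$. For $\Lambda$ large enough in terms of $c$, Claim~\ref{clm:drop} gives $g(s,a)-g(s,b)\ge c$.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:geom}]
Item (a) is trivial if two of the vertices coincide, and otherwise follows from Claim~\ref{clm:ultra}. Item (b) follows from Claim~\ref{clm:equi} applied with $c+2$. For (c), the function $\clip(g(x,\cdot)-i)$ has energy at most $1$. It differs from $\rho_{x,i}$ by at most $1/N$ away from $x$, and by at most $1$ at $x$. Thus $\sqrt{\En(\rho_{x,i})}\le1+\sqrt{3N(2/N)^2}+\sqrt9\le5$.
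\end{proof}

\subsection{Counting the covers}\label{sec:pack}

In this subsection we use Lemma~\ref{lem:geom}(a) repeatedly and without further mention.

\begin{clm}\label{clm:marks}
Let $Z\subseteq V$. One can assign a number $\lambda(u)$ to each $u\in Z$ so that the following holds. For any distinct $q,q'\in Z$, with $\beta=\gamma(q,q')$, some $u\in Z$ satisfies
\[
\beta-6\le\lambda(u)<\beta+4\qquad\text{and}\qquad\gamma(q,u)\ge\beta-3 .
\]
\end{clm}
\begin{proof}
Order $Z$ by farthest-first traversal. That is, $u_1$ is arbitrary, with $\lambda(u_1)=-\infty$. For $j>1$, the vertex $u_j$ minimizes $\max_{i<j}\gamma(u_i,\cdot)$ among the remaining vertices, and $\lambda(u_j)$ is this minimum. Then $\lambda$ is nondecreasing along the order. For every real $\mu$, each vertex of $Z$ has $\gamma\ge\mu$ with some vertex of the prefix $\{u:\lambda(u)<\mu\}$, possibly itself.

Take $\mu=\beta+4$, and let $v,v'$ be such vertices for $q,q'$. They are distinct, as otherwise $\gamma(q,q')\ge\beta+1$. Also $\gamma(q,v')\ge\beta-3$ and $\gamma(v,v')\ge\beta-6$. The later of $v$ and $v'$ is as required.
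\end{proof}

\begin{clm}\label{clm:pack}
Let $Y\subseteq V$ be a set in which no two distinct vertices cover each other. Then $|Y|=O(k)$.
\end{clm}
\begin{proof}
Say that a set $Z$ \emph{serves} $y$ if it contains vertices
\[
q_y\in\In(y)\cap B(y,\ell(y))\qquad\text{and}\qquad q'_y\in\Out(y)\setminus B(q_y,\hi(y)+1).
\]
The first of these two sets has weight more than $2\eta-\eta=\eta$. The second has weight more than $\eta$ for every choice of $q_y$, by the maximality of $\hi(y)$. Draw two independent batches of $4k$ independent vertices, with probabilities proportional to $w$. A batch hits any fixed set of weight more than $\eta$ with probability at least $1/2$. So each $y$ is served with probability at least $1/4$. We may therefore fix a set $Z$ with $|Z|\le8k$ that serves at least a quarter of $Y$.

For a served $y$ we have $\ell(y)-13\le\gamma(q_y,q'_y)<\hi(y)+1$. Charge $y$ to the vertex $u\in Z$ that Claim~\ref{clm:marks} provides for $q_y,q'_y$. With $\lambda=\lambda(u)$, this gives
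\begin{equation}\label{eq:charge}
\ell(y)-19\le\lambda\le\hi(y)+5\qquad\text{and}\qquad\gamma(q_y,u)\ge\lambda-7 .
\end{equation}
It remains to show that a fixed $u$ is charged $O(1)$ times.

\emph{Vertices with $\ell(y)>\lambda-10$.}
By \eqref{eq:charge}, their levels $\ell(y)$ take at most $29$ values, and each of them satisfies $\gamma(y,u)\ge\min\{\ell(y),\lambda-7\}-3\ge\ell(y)-29$. Two such vertices $x,y$ with the same level $i$ have $\gamma(x,y)\ge i-32$. They also have $\gamma(x,y)<i+2$, since otherwise $f_x(y)=f_y(x)=1$. By Lemma~\ref{lem:geom}(b), there are at most $29M(34)$ vertices of this kind.

\emph{Vertices with $\ell(y)\le\lambda-10$.}
We show that there is at most one. Suppose that $x\ne y$ are both charged to $u$, with $\ell(y)\le\ell(x)\le\lambda-10$. By \eqref{eq:charge}, $\gamma(q_x,q_y)\ge\lambda-10\ge\ell(x)$. Hence
\[
\gamma(x,q_y)\ge\ell(x)-3\qquad\text{and}\qquad\gamma(x,y)\ge\ell(y)-6 .
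\]
Every $v\in\In(y)$ has $\gamma(q_y,v)\ge\hi(y)-3\ge\ell(x)$, and so $\gamma(x,v)\ge\ell(x)-6$. Thus $\In(y)\subseteq\Out(x)$. The bound on $\gamma(x,y)$ gives $B(x,\ell(y)-7)\subseteq\Out(y)$. Together,
\[
B(x,\ell(y)-7)\setminus\Out(x)\subseteq\Out(y)\setminus\In(y),
\]
and the set on the right has weight at most $\eta$. Therefore $\lo(x)\le\ell(y)-7$. Since also $\lo(y)\le\ell(y)-10$, we obtain $\rho_{x,\lo(x)}(y)=\rho_{y,\lo(y)}(x)=1$.

Now let $v\in\{x,y\}$, and suppose that $f'_v$ is given by the second case of Definition~\ref{dfn:prop}. Then $w(\In(v))>2\eta$. Any vertex $v'$ with $\gamma(z(v),v')>\hi(v)-1$ satisfies $\In(v)\subseteq B(v',\hi(v)-4)$, and hence $\ell(v')\ge\hi(v)-4\ge\lambda-9$. So $v'$ is neither $x$ nor $y$, which means that $\rho_{z(v),\hi(v)-1}$ vanishes at both. We conclude that $f'_x(y)=f'_y(x)=1$, contradicting the assumption on $Y$.
\end{proof}

\begin{cor}\label{cor:harm}
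Let $m(v)$ be the number of proposals that equal $1$ at $v$. Then $\sum_{v}1/m(v)=O(k)$.
\end{cor}
\begin{proof}
Join two distinct vertices if they cover each other, and let $d_v$ be the degree of $v$ in this graph. Then $m(v)\ge d_v+1$. In a uniformly random order, the vertices that precede all their neighbors form an independent set of expected size $\sum_v1/(d_v+1)$. Apply Claim~\ref{clm:pack}.
\end{proof}

\subsection{Bounding the size of the separator}\label{sec:round}

Let $\pi$ and $\theta$ be uniform and independent.

\begin{clm}\label{clm:minwise}
For $f\in X\subseteq\Phi$, the probability that $f$ is the first member of $X$ is $O(1/|X|)$.
\end{clm}
\begin{proof}
Assume $|X|\ge2$, and condition on $\pi$ taking the value $j\in\{0,\dots,p-1\}$ at the index of $f$. The number of other members of $X$ with a smaller value is a sum of $4$-wise independent indicators with mean $\mu_j=(|X|-1)j/p$. Its fourth central moment is at most $\mu_j+3\mu_j^2$, so it is zero with probability at most $\min\{1,4/\mu_j^2\}$. The average of this bound over $j$ is $O(1/p+1/|X|)$, and $p\ge|X|$.
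\end{proof}

\begin{clm}\label{clm:size}
The expected size of $F(\pi,\theta)$ is $O(\sqrt{kN})$.
\end{clm}
\begin{proof}
For an edge $e=uv$ and $f\in\Phi$, let $\kappa_e(f)$ be the number of proposals whose maximum on $\{u,v\}$ is at least that of $f$. If $u$ and $v$ receive different labels, then the first member $f$ of $\Phi_\theta(u)\cup\Phi_\theta(v)$ belongs to exactly one of these two sets. All values are multiples of $1/N$, so a given $f$ belongs to exactly one of them with probability $|\nabla f(e)|$. When it does, the union has at least $\kappa_e(f)$ members. By Claim~\ref{clm:minwise} and Cauchy--Schwarz, the expected size of $F(\pi,\theta)$ is at most a constant times
\[
\sum_{e}\sum_{f\in\Phi}\frac{|\nabla f(e)|}{\kappa_e(f)}
\le\Big(\sum_{f\in\Phi}\En(f)\Big)^{1/2}\Big(\sum_e\sum_{f\in\Phi}\frac1{\kappa_e(f)^2}\Big)^{1/2}.
\]
By Lemma~\ref{lem:geom}(c), $\sum_f\En(f)\le75N$. For the other factor, fix $e=uv$ and sort the proposals by decreasing maximum on $\{u,v\}$. The $j$th proposal has $\kappa_e\ge\max\{j,m(u)\}$, so $\sum_f\kappa_e(f)^{-2}\le2/m(u)$. The sum over all edges is at most $18\sum_u1/m(u)$, which is $O(k)$ by Corollary~\ref{cor:harm}.
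\end{proof}

We can now prove the main theorem.

\begin{proof}[Proof of Theorem~\ref{thm:main}]
If $k\ge n$, output all vertices. Otherwise construct $T$, place the weight of each $v\in V(G)$ on one vertex of $K_v$, and run \textsf{Separate}. Its output $S_T$ has at most $4k+O(\sqrt{kN})=O(\sqrt{kn})$ vertices, by Claim~\ref{clm:size}. A component of $T-S_T$ avoids $S_0$, and all its vertices have the same label. By Observation~\ref{obs:support}, it has weight at most $W/k$.

Output $S=\{v:K_v\cap S_T\ne\emptyset\}$. Then $|S|\le|S_T|$. For each component of $G-S$, the sets $K_v$ of its vertices lie in a single component of $T-S_T$, so it has weight at most $W/k$.

As for the space, a pair $(\pi,\theta)$ takes $O(\log n)$ bits. The quantities in Definition~\ref{dfn:prop}, the labels, and the sizes $|F(\pi,\theta)|$ are never tabulated. Each is recomputed when needed, by a constant number of nested loops over ranges of polynomial size. These loops only add and compare weights and evaluate $\pi$ and $\gamma$. By Claim~\ref{clm:compute}, the total space is logarithmic.
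\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:sep}]
Take $k=3$, and order the components of $G-S$ by their smallest vertices. One part is the shortest prefix of weight at least $W/3$, or all components if there is no such prefix. The other part is the rest. Both have weight at most $2W/3$.
\end{proof}

\section{Extension to nested dissection}\label{sec:forest}

We keep the triangulation $T$ and the function $\gamma$. The pieces of the recursion are enclosed in sets of the following form.

\begin{dfn}[Shells]
A \emph{shell} is a triple $\sigma=(z,i,j)$ with $z\in V$ and integers $0\le i\le j\le N+20$. We also allow $j=\infty$. For $c\ge0$ let
\[
\sigma^{[c]}=\{v:\ i-c\le\gamma(z,v)\le j+c\},
\]
and let $\size(\sigma)=|\sigma^{[4]}|$. A list of shells \emph{covers} a set $X$ if the sets $\sigma^{[0]}$ of its members do.
\end{dfn}

\begin{obs}\label{obs:double}
Let $c$ be a positive integer. Every set $X\subseteq B(z,i)$ is contained in the union of at most $M(c+3)$ balls $B(x,i+c)$ with $x\in X$.
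\end{obs}
\begin{proof}
Take as centers a maximal subset of $X$ whose pairs have $\gamma<i+c$. These pairs also have $\gamma\ge i-3$, so Lemma~\ref{lem:geom}(b) applies.
\end{proof}

\begin{clm}\label{clm:cover}
There is an absolute constant $M_0$ with the following property. For every shell $\sigma$ of size $m\ge2$, the set $\sigma^{[1]}$ is covered by at most $M_0$ shells of size at most $m/2$.
\end{clm}
\begin{proof}
Let $\sigma=(z,i,j)$ and $P=\sigma^{[4]}$. Let $\mu$ be the $\lceil m/2\rceil$th smallest value of $\gamma(z,\cdot)$ on $P$. It is finite, since $m\ge2$. Take the shells
\[
(z,\ i,\ \min\{j,\lfloor\mu\rfloor-5\})\qquad\text{and}\qquad(z,\ \max\{i,\lfloor\mu\rfloor+5\},\ j),
\]
omitting either one if its range is empty. The size of the first counts only vertices of $P$ with value less than $\mu$. The size of the second counts only vertices of $P$ with value greater than $\mu$. So both sizes are at most $m/2$.

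On the remaining vertices of $\sigma^{[1]}$, the function $\gamma(z,\cdot)$ takes values in at most $12$ intervals $[l,l+1]$ with $l$ an integer. Fix one such interval. By Observation~\ref{obs:double}, the corresponding vertices lie in $O(1)$ balls $B(y,l+15)$, each centered at one of these vertices. It suffices to cover one such ball $Q=B(y,l+15)$ by $O(1)$ shells of size at most $m/2$.

Since $\gamma(z,y)\le l+1$, two applications of Lemma~\ref{lem:geom}(a) give $|\gamma(z,v)-\gamma(z,y)|\le3$ for every $v\in B(y,l+5)$. As $y\in\sigma^{[1]}$, it follows that
\begin{equation}\label{eq:inside}
B(y,l+5)\subseteq P .
\end{equation}
Let $h$ be the largest integer such that $|B(z',h)|>m/2$ for some $z'\in Q$, and fix such a $z'$. Then $0\le h\le N$ and $Q\subseteq B(z',l+12)$. By Observation~\ref{obs:double}, the set $Q\cap B(z',h-5)$ is covered by $O(1)$ shells $(x,h+5,\infty)$ with $x\in Q$. Each has size $|B(x,h+1)|\le m/2$, by the choice of $h$.

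If $h-5\le l+12$, these shells cover $Q$. Otherwise the rest of $Q$ is covered by the shell $(z',l+12,h-5)$. Its size is at most $|B(z',l+8)\setminus B(z',h)|$. By \eqref{eq:inside},
\[
B(z',h)\subseteq B(z',l+8)\subseteq B(y,l+5)\subseteq P,
\]
so this size is less than $m/2$.
\end{proof}

\paragraph{The cuts of a shell.}
Let $\size(\sigma)=m\ge2$. The \emph{children} of $\sigma$ are the members $\sigma_1,\sigma_2,\dots$ of the lexicographically first list that satisfies Claim~\ref{clm:cover}. Such a list has $O(\log N)$ bits, so it can be found by exhaustive search.

For a child $\sigma_l=(z,i,j)$, let $\varphi_l=\min\{\rho_{z,i-1},1-\rho_{z,j}\}$, omitting the second term if $j=\infty$. This function equals $1$ on $\sigma_l^{[0]}$, vanishes outside $\sigma_l^{[1]}$, and has energy at most $50$. The subgraph induced by $\sigma^{[1]}$ has at most $3m$ edges. For a uniform $\theta\in\{0,\frac1N,\dots,\frac{N-1}N\}$, the expected number of these edges that leave $\{\varphi_l>\theta\}$ is the sum of $|\nabla\varphi_l|$ over them. By Cauchy--Schwarz, this is at most $\sqrt{150m}$.

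Let $U_l=\{\varphi_l>\theta\}$ for the first $\theta$ that minimizes this number. Let $S(\sigma)$ be the set of endpoints of the edges of this subgraph that leave some $U_l$. Then $|S(\sigma)|=O(\sqrt m)$. If $\size(\sigma)\le1$, let $S(\sigma)=\sigma^{[1]}$. All these objects depend on $\sigma$ alone.

\begin{center}
\fbox{\begin{minipage}{0.94\textwidth}
\textbf{Address}$(v)$
\begin{enumerate}
\item Let $\sigma=(t,0,\infty)$, and let the address be the empty word.
\item While $v\notin S(\sigma)$: find the first $l$ with $v\in U_l$, append $l$ to the address, and replace $\sigma$ by $\sigma_l$.
\item \textbf{Return} the address.
\end{enumerate}
\end{minipage}}
\end{center}

\begin{proof}[Proof of Theorem~\ref{thm:forest}]
The procedure maintains $v\in\sigma^{[1]}$, since the sets $U_l$ cover $\sigma^{[1]}$ and $U_l\subseteq\sigma_l^{[1]}$. After $d$ steps, $\size(\sigma)\le N/2^d$. So the procedure stops after $O(\log N)$ steps. The address is a word over an alphabet of constant size, and only the current shell is kept between steps. The space is therefore $O(\log N)$.

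Declare $u$ to be an ancestor of $v$ if the address of $u$ is a proper prefix of the address of $v$, or if the addresses are equal and $u\le v$. This defines a rooted forest on $V$. Every ancestor of $v$ lies in $S(\sigma)$ for one of the shells $\sigma$ visited by $v$. Hence the depth is $\sum_dO(\sqrt{N/2^d})=O(\sqrt N)$.

Let $uv\in E$. As long as $u$ and $v$ are at the same shell $\sigma$ and neither is in $S(\sigma)$, they belong to the same sets $U_l$, and so move to the same child. Thus one address is a prefix of the other, and we have an elimination forest of $T$.

In an elimination forest, every connected set contains a vertex that is an ancestor of all its members. Represent $v\in V(G)$ by this vertex of $K_v$, and restrict the ancestor relation to the representatives. If $uv\in E(G)$, take an edge between $K_u$ and $K_v$. Both representatives are ancestors of its deeper endpoint, so they are comparable. This gives an elimination forest of $G$ of depth $O(\sqrt n)$. Its parent function is computed in logarithmic space by comparing addresses.
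\end{proof}

\end{document}
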